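\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\rep}{rep}
\DeclareMathOperator{\gldim}{gl.dim}
\newcommand{\md}{\textnormal{mod-}}
\newcommand{\Md}{\textnormal{Mod-}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
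\newcommand{\st}[1]{\underline{(#1)}}
\renewcommand{\phi}{\varphi}

\title[Decidability of modules over tame algebras]{Decidability of theories of modules over tame algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a finite-dimensional algebra over a recursive algebraically closed field has decidable theory of modules if and only if it is tame. This is Prest's conjecture for such fields, and it extends Gregory's theorem on tubular algebras to all tame algebras. Both directions come from a characterisation of tameness: an algebra is tame exactly when each finite-dimensional module is a direct summand of a generator-cogenerator whose endomorphism ring has global dimension at most three.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The theory of modules over a ring $R$ is decidable if some algorithm determines which first order sentences hold in every $R$-module. Baur proved that vector spaces with four distinguished subspaces have a decidable theory \cite{Bau80}, and that those with five do not \cite{Bau75}. The subspace problem passes from tame to wild at the same point, and Prest conjectured that this is a general phenomenon.

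\begin{conjecture*}[{\cite{Pre88}}]
A finite-dimensional algebra over a suitably recursive field has decidable theory of modules if and only if it is tame.
\end{conjecture*}

Decidability was proved for tame hereditary algebras by Prest \cite{Pre85} and Geisler \cite{Gei94}. Gregory \cite{Gre} proved it for tubular algebras over recursive algebraically closed fields, which gave the first non-domestic examples. Her proof uses a detailed description of the module category and of its Ziegler spectrum. Undecidability was proved for strictly wild algebras by Prest \cite{Pre96}, and for finitely controlled wild algebras by Gregory and Prest \cite{GP16}.

We prove both directions of the conjecture over algebraically closed fields.

\begin{theorem*}
Let $R$ be a finite-dimensional algebra over a recursive algebraically closed field. The theory of $R$-modules is decidable if and only if $R$ is tame.
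\end{theorem*}

The theorem applies, for example, to all special biserial algebras, including the Gelfand--Ponomarev algebras, and to all tame blocks of group algebras. One algorithm works for all tame algebras over the given field. In the wild case we also show that the theory of the finite-dimensional modules is undecidable. The decidability statement extends to all infinite recursive fields, see \ref{infinitefields}. We do not treat finite fields, or the converse over fields which are not algebraically closed.

No classification of modules over a general tame algebra is available. We use the following result instead, which is part of \ref{char}.

\begin{theorem*}
A finite-dimensional algebra $R$ over an algebraically closed field is tame if and only if every finite-dimensional $R$-module is a direct summand of a generator-cogenerator $X$ with $\gldim\End_R(X)\leq 3$.
\end{theorem*}

The closest earlier result is the recent theorem of Chen, Chen, Wen and Xia \cite{CCWX} that a tame algebra has representation dimension at most three, that is, that \emph{some} such $X$ exists. We need $X$ to contain an arbitrary prescribed module. Their proof shows that the quotients of finite sums of copies of $\rad R$ form a category of finite type. That idea suggested Proposition \ref{bounded} below, although we do not use their results.

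Our construction of $X$ follows the pattern of the reduction algorithms of Drozd and Belitskii \cite{Dro79,CB88,Ser00}: a projective presentation is specified one block at a time. Those algorithms discard modules along the way, which is harmless in a fixed dimension. We keep all modules and refine an exact structure instead, preserving the condition $\Ext^2=0$. Either the prescribed module eventually becomes projective, or we meet a definable copy of the five-subspace problem. In the first case, questions about pp-pairs become linear questions about representations of a generalised Kronecker quiver, and these can be decided. In the second case the theory is undecidable.

Sections \ref{stages}--\ref{reduction} contain the construction, and Section \ref{generators} the characterisation of tame algebras. The algorithm is in Section \ref{algorithms}, and the main theorem is proved in Section \ref{main}.

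\section{Background}

Throughout, $k$ is an algebraically closed field, $R$ is a finite-dimensional $k$-algebra and $D=\Hom_k(-,k)$. We write $\Md R$ for the category of right $R$-modules and $\md R$ for the finite-dimensional ones. Categories and functors are $k$-linear. We often write $(M,N)$ for a space of morphisms and $\Ext$ for $\Ext^1$. For a functor $F$, a morphism $g$ and an element $u$, we abbreviate $F(g)(u)$ to $gu$.

\subsection{Tame and wild algebras}
We count algebras of finite representation type as tame. By Drozd's theorem \cite{Dro79,CB88}, $R$ is either tame or wild, and not both. If $R$ is wild then, for every finite-dimensional algebra $\Lambda$, there is an exact functor $\md\Lambda\to\md R$ which preserves indecomposability and reflects isomorphism type \cite[XIX.1]{SS07}.

An \textbf{interpretation functor} between module categories is one which commutes with products and direct limits.

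\begin{theorem}[{\cite[Section 5]{GP16}}]\label{GP}
Let $R$ and $\Lambda$ be finite-dimensional $k$-algebras. Suppose that the image of some interpretation functor $\Md R\to\Md\Lambda$ lies in no proper definable subcategory. If $R$ is tame then so is $\Lambda$.
\end{theorem}

The hypothesis on the image holds if every finite-dimensional $\Lambda$-module is a direct summand of a module in the image.

\subsection{Coherent functors and pp-pairs}
Let $\T$ be a Hom-finite Krull--Schmidt category. We consider covariant functors from $\T$ to finite-dimensional vector spaces. The category $\T$ is \textbf{dualising} if the cokernels of maps $(Z',-)\to(Z,-)$ are the same functors as the kernels of maps $D(-,Z)\to D(-,Z')$. We then call these functors \textbf{coherent}. They are closed under kernels, cokernels and extensions, and $D$ exchanges the coherent functors on $\T$ with those on $\T^{\mathrm{op}}$. The category $\md R$ is dualising, and so is every functorially finite subcategory of it \cite[2.3]{AS81}.

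For $Z$ indecomposable, $S_Z$ denotes the simple functor at $Z$. It is the image of the map $(Z,-)\to D(-,Z)$ given by composition and $\End(Z)/\rad\End(Z)=k$. The dimension of $S_Z(M)$ is the multiplicity of $Z$ as a summand of $M$.

A coherent functor on $\md R$ extends uniquely to a functor on $\Md R$ commuting with direct limits. The extensions are exactly the functors $M\mapsto\phi(M)/\psi(M)$ given by pp-pairs. Coherent subfunctors correspond to pp-formulas between $\psi$ and $\phi$. See \cite[10.2]{Pre09}.

\begin{definition}
A \textbf{universal system} on $\T$ is a coherent functor $W$ with coherent subfunctors $W_1,\dots,W_5$ such that every finite-dimensional vector space with five subspaces is isomorphic to $(W(M);W_1(M),\dots,W_5(M))$ for some $M\in\T$.
\end{definition}

Taking annihilators turns a universal system on $\T$ into one on $\T^{\mathrm{op}}$.

\subsection{Generator-cogenerators}
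A short exact sequence of $R$-modules is \textbf{$X$-exact} if it stays exact under $\Hom_R(X,-)$. The next lemma goes back to Auslander \cite{Aus71}.

\begin{lemma}\label{auslander}
Let $X\in\md R$ be a generator-cogenerator. Then $\gldim\End(X)\leq3$ if and only if every $M\in\md R$ has an $X$-exact sequence $0\to X_1\to X_0\to M\to0$ with $X_0,X_1\in\add X$. In this case every $M\in\Md R$ has an $X$-exact sequence
\[0\to X\otimes_k V_1\to X\otimes_k V_0\to M\to 0\]
for some vector spaces $V_0,V_1$.
\end{lemma}
\begin{proof}
The functor $\Hom(X,-)$ identifies the summands of sums of copies of $X$ with the projective $\End(X)$-modules, and it reflects exactness. So the kernel of a map between finitely generated projective $\End(X)$-modules has the form $\Hom(X,M)$. Conversely, an injective copresentation of any module $M$ exhibits $\Hom(X,M)$ as the kernel of a map between projectives. This gives the equivalence, and a resolution of length at most one for arbitrary $M$. Adding a sufficiently large sum of copies of $X$ to both terms puts it in the stated form.
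\end{proof}

\subsection{Baur--Monk and decidability}\label{baurmonk}
Let $R$ be a finite-dimensional algebra over an infinite recursive field. By the Baur--Monk theorem, every sentence is effectively equivalent to a boolean combination of statements $\phi/\psi\neq0$. Also, pp-pairs commute with direct sums. So the theory of $R$-modules is decidable provided that we can answer the following question (compare \cite[Section 2]{Gre}):
\begin{equation}\tag{Q}\label{Q}
\text{given pp-pairs $F,G$, is there $M\in\Md R$ with $F(M)\neq0=G(M)$?}
\end{equation}

A \textbf{quasi-identity} is a universally quantified implication whose hypothesis is a finite set of equations between semigroup words and whose conclusion is one such equation.

\begin{theorem}[Gurevich \cite{Gur66}, see also \cite{GL84}]\label{gurevich}
No recursive set of quasi-identities contains all those which hold in every semigroup and none of those which fail in some finite semigroup.
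\end{theorem}

\section{Stages and hereditary structures}\label{stages}

In Sections \ref{stages}--\ref{reduction} we fix a dualising category $\T$.

\subsection{Stages and steps}
A \textbf{stage} is a Hom-finite Krull--Schmidt category $\K$ with a dense functor $\T\to\K$ along which all the functors $(Z,-)$ and $D(-,Z)$ on $\K$ pull back to coherent functors. We call a functor on $\K$ coherent if its pull-back is. Coherent functors on $\K$ are closed under kernels, cokernels and extensions. By density, each is a quotient of some $(Z,-)$ and a subfunctor of some $D(-,Z)$.

Let
\[\eps\colon\quad 0\to U'\to E\to U\to 0\]
be an exact sequence of coherent functors on $\K$. We call $U$ and $U'$ its \textbf{ends}. The category $\K[\eps]$ has as objects the pairs $(M,s_M)$, where $M\in\K$ and $s_M$ is a linear section of $E(M)\to U(M)$. Its morphisms are defined by the exact sequence
\begin{equation}\label{homseq}
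0\to\K[\eps](M,N)\to\K(M,N)\xrightarrow{\ \partial\ }\Hom_k(UM,U'N),
\end{equation}
where $\partial g=E(g)s_M-s_NU(g)$. This is a bimodule problem with derivation. If $\eps$ is split then an object of $\K[\eps]$ amounts to an object $M$ with a linear map $U(M)\to U'(M)$.

We call $\eps$ a \textbf{step} if we are given a lift of $\T\to\K$ to a dense functor $\T\to\K[\eps]$. Then $\K[\eps]$ is a stage, by \eqref{homseq}. We regard functors on $\K$ as functors on $\K[\eps]$ without change of notation. A simple functor on $\K$ need not be simple on $\K[\eps]$.

Steps can be \textbf{subdivided}. Given a coherent subfunctor $U_1\subseteq U$, we may first choose the section over $U_1$. This is a step with ends $U_1,U'$. What remains is the step $0\to U'\to E/s(U_1)\to U/U_1\to0$ on the new stage. Dually, given $U'_1\subseteq U'$, we may first choose the section modulo $U'_1$, and then perform a step with ends $U,U_1'$. The intermediate categories are stages because the forgetful functors are surjective on objects.

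All these notions are self-dual under passage to $\K^{\mathrm{op}}$ and dual functors.

\subsection{Hereditary structures}
For exact categories we refer to \cite{Buh10,DRSS99}. Given an exact structure, a functor is exact, left exact or right exact if it is so on conflations. If two terms of a short exact sequence of functors are exact then so is the third. Hence, for a map between exact functors, exactness of one of its kernel, image and cokernel implies exactness of all three. The kernel of a map between left exact functors is left exact, and dually.

A \textbf{projective generator} is a projective object $P$ such that every object admits a deflation from an object of $\add P$. Injective cogenerators are defined dually.

\begin{definition}
A \textbf{hereditary structure} on a stage is an exact structure which has a projective generator and an injective cogenerator, and for which $\Ext^2=0$. A \textbf{refinement} of it is a hereditary structure whose conflations are among the given ones.
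\end{definition}

The condition $\Ext^2=0$ is equivalent to right exactness of $\Ext$ in either variable. It is also equivalent to every object having projective (or injective) dimension at most one.

\begin{lemma}\label{criterion}
An exact structure on a stage has a projective generator if and only if there is a coherent functor $F$ such that the deflations are exactly the morphisms $g$ with $F(g)$ surjective. The dual statement also holds.
\end{lemma}
\begin{proof}
If $P$ is a projective generator, take $F=(P,-)$ and use \cite[7.6]{Buh10}. Conversely, let $u\in F(P)$ define a projective cover $(P,-)\to F$. If $p\colon L\to P$ is a deflation then $u=pgu$ for some $g\colon P\to L$. By minimality $pg$ is invertible, so $P$ is projective. A right $\add P$-approximation of any object is made surjective by $F$, so it is a deflation.
\end{proof}

\begin{lemma}\label{lift}
Let $\K$ have a hereditary structure and let $\eps$ be a step with exact ends. The sequences in $\K[\eps]$ which are conflations in $\K$ form a hereditary structure. We call it the \textbf{lifted structure}.
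\end{lemma}
\begin{proof}
The functor $E$ is exact. So if a morphism of $\K[\eps]$ is a deflation in $\K$, the section restricts to its kernel, and this gives a kernel in $\K[\eps]$. The dual holds for inflations. Thus a morphism is a deflation or an inflation exactly when it is one in $\K$. The pull-back of a deflation $L\to M$ along $M'\to M$ is the kernel of the deflation $L\oplus M'\to M$, and dually. So the axioms of an exact category are inherited. By \ref{criterion}, there are a projective generator and an injective cogenerator.

Let $N\to N''$ be a deflation and $N''\to L''\to M$ a conflation in $\K[\eps]$. In $\K$, the latter is the push-out of a conflation $N\to L\to M$. Since $U'(L)\to U'(L'')$ is onto, so is
\[E(L)\to U(L)\times_{U(L'')}E(L'').\]
Hence we can extend $s_N$ from $U(N)$ to a section $s_L$ on $U(L)$ which is compatible with $s_{L''}$. Then $N\to L\to M$ is a conflation in $\K[\eps]$ with the given push-out. So $\Ext(M,-)$ is right exact.
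\end{proof}

\section{Making bounded functors exact}

A functor $F$ is \textbf{bounded} if there is $b$ with $\dim F(N)\leq b$ for all indecomposable $N$.

\begin{proposition}\label{bounded}
Let $\K$ be a stage with a hereditary structure, and let $F$ be a bounded coherent functor which is left exact or right exact. Then $F$ is exact for some refinement.
\end{proposition}

By duality we may assume that $F$ is left exact. Let $P$ be a projective generator and $I$ an injective cogenerator. Write $\st{Z,M}$ for the morphisms modulo those factoring through projectives. The functor $\st{Z,-}$ is coherent. So is $D\Ext(-,N)$, as one sees from an injective resolution of $N$. The latter functor is left exact and vanishes on projectives.

\begin{lemma}\label{leftexact}
\begin{enumerate}[(i)]
\item The functor $\st{Z,-}$ is left exact.
\item Let $G$ be coherent and left exact, with projective cover $(Z,-)\to G$. Then $\st{Z,-}$ is a quotient of $G$. It equals $G$ if $G(P)=0$.
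\item Evaluation at $I$ is a fully faithful functor from left exact functors to $\End(I)$-modules.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $N\to L\to M$ be a conflation. Exactness at $\st{Z,L}$ holds because maps from projectives to $M$ lift to $L$. Suppose that a composite $Z\to N\to L$ factors through a deflation $P'\to L$ with $P'$ projective. Then $Z\to N$ factors through the pull-back $N\times_LP'$. This is the kernel of the deflation $P'\to M$, so it is projective.

(ii) Let $z\in G(Z)$ define the cover, and let $g\colon Z\to M$ satisfy $gz=0$. Take a deflation $P'\to M$ with $P'$ projective, and let $K$ be the kernel of the deflation $Z\oplus P'\to M$. Then $(z,0)$ comes from $G(K)$, so from $rz$ for some $r\colon Z\to K$. The composite $Z\to K\to Z$ fixes $z$ and is therefore invertible. Hence $g$ factors through $P'$. Both claims follow.

(iii) Each $M$ has a conflation $M\to I^0\to I^1$ with $I^0,I^1\in\add I$, and then $G(M)=\ker(G(I^0)\to G(I^1))$. So a homomorphism $G(I)\to G'(I)$ extends uniquely to a natural map.
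\end{proof}

\begin{proof}[Proof of \ref{bounded}]
Let $(X_0,-)\to F$ be a projective cover. By \ref{leftexact}(ii), $\st{X_0,-}$ is bounded, say by $b$. Let $\C$ be the class of objects $Z$ admitting a morphism $X_0^n\to Z$ which is an epimorphism in the stable category. This means that $\st{Z,-}\to\st{X_0^n,-}$ is injective. The class $\C$ contains $X_0$ and is closed under sums and summands.

\emph{Claim 1. Every $M$ has a right $\C$-approximation $\pi\colon Z\to M$ in the stable category such that the kernel of $Z\oplus P'\to M$ is projective. Here $P'\to M$ is a deflation with $P'$ projective.}

We work in the stable category. Let $\pi_0\colon X_0^n\to M$ be given by a basis of $\st{X_0,M}$. Intersections of two left exact subfunctors are left exact, and such subfunctors are determined by their values at $I$. So there is a smallest coherent left exact subfunctor of $\st{X_0^n,-}$ containing $\pi_0$. By \ref{leftexact}(ii) it has the form $\st{Z,-}$. Thus $\pi_0=\pi e$, where $e\colon X_0^n\to Z$ is an epimorphism, and no proper coherent left exact subfunctor of $\st{Z,-}$ contains $\pi$.

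Let $e'\colon X_0^m\to Z'$ be an epimorphism and let $g\colon Z'\to M$. Write $ge'=\pi et$ with $t\colon X_0^m\to X_0^n$. The maps $q$ starting at $Z$ for which $qet$ factors through $e'$ form a subfunctor of $\st{Z,-}$. It is isomorphic to the kernel of a map $\st{Z,-}\oplus\st{Z',-}\to\st{X_0^m,-}$, so it is coherent and left exact. It contains $\pi$, and hence $1_Z$. So $et=re'$ for some $r$, and $g=\pi r$ because $e'$ is an epimorphism. Therefore $\pi$ is an approximation.

An element of $D\Ext(Z,N)$ which is killed by $\pi$ defines a map $\st{Z,-}\to D\Ext(-,N)$ whose kernel is coherent, left exact and contains $\pi$. So the element is zero. Thus $\Ext(M,N)\to\Ext(Z,N)$ is onto for every $N$. If $K$ is the kernel of $Z\oplus P'\to M$ then
\[\Ext(M,N)\to\Ext(Z,N)\to\Ext(K,N)\to0\]
is exact, so $K$ is projective.

\emph{Claim 2. Up to isomorphism, $\C$ contains only finitely many non-projective indecomposables.}

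This is the usual argument for the first Brauer--Thrall conjecture. If $Z\in\C$ is indecomposable then the map $X_0^n\to Z$ given by a basis of $\st{X_0,Z}$ is a stable epimorphism, with $n\leq b$. So $\dim\st{Z,I}\leq b\dim\st{X_0,I}$. By \ref{leftexact}(i) and (iii), $Z\mapsto\st{Z,I}$ is fully faithful on the stable category. The Harada--Sai lemma now gives $m$ such that every composite of $m$ non-isomorphisms between non-projective indecomposables of $\C$ is stably zero.

For $Z$ indecomposable, $D(-,Z)/S_Z$ embeds in some $D(-,L)$. So there is a right almost split map $L\to Z$. Compose it with the approximation of $L$ from Claim 1. We obtain a radical map $c(Z)\to Z$, with $c(Z)\in\C$, through which all radical maps from $\C$ to $Z$ factor stably.

Let $\Sigma_0$ be the set of non-projective indecomposable summands of a $\C$-approximation of $I$. Let $\Sigma_{j+1}$ consist of those of the objects $c(Z)$ with $Z\in\Sigma_j$. These sets are finite. Suppose that an indecomposable $Z'\in\C$ is isomorphic to no member of $\Sigma_0\cup\dots\cup\Sigma_m$. Then every map $Z'\to I$ is stably a sum of maps factoring through composites of $m$ non-isomorphisms as above. So $\st{Z',I}=0$, and $Z'$ is projective. This proves Claim 2.

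Let $X$ be the sum of these finitely many objects. The conflations on which $(X,-)$ is exact form an exact structure \cite[Section 1]{DRSS99}. The conflations $K\to Z\oplus P'\to M$ of Claim 1 belong to it. So $P\oplus X$ is a projective generator and $\Ext^2=0$. Its inflations are the morphisms made injective by the coherent functor $D(-,I)\oplus\Ext(X,-)$, so it has an injective cogenerator by \ref{criterion}. Finally $X_0$ is now projective, so its quotient $F$ sends deflations to surjections. As $F$ is left exact, it is exact.
\end{proof}

We next treat the addition of unconstrained linear maps. For an acyclic quiver $Q$, let $\rep Q$ be the category of finite-dimensional representations, regarded as a stage over itself.

\begin{lemma}\label{quiver}
Let $\K$ be a stage with a hereditary structure. Let $Q$ be a quiver with an exact coherent functor $F_i$ on $\K$ for each vertex $i$. Suppose that we are in one of the following situations.
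\begin{enumerate}[(a)]
\item $Q$ is a disjoint union of quivers of type $A$. An object of $\K'$ is an object $M$ of $\K$ with a linear map $F_i(M)\to F_j(M)$ for each arrow $i\to j$.
\item $Q$ is the Kronecker quiver and $\iota\colon F_1\to F_2$ is a natural map with exact cokernel. An object of $\K'$ is an object $M$ of $\K$ with a linear map $x\colon F_1(M)\to F_2(M)$. The two arrows of $Q$ act by $\iota$ and $x$.
\end{enumerate}
Assume that the split sequences defining $\K'$ are steps, and let $T\colon\K'\to\rep Q$ be the resulting functor. Given finitely many coherent functors $\Phi$ on $\rep Q$, there is a hereditary structure on $\K'$ for which $\K'\to\K$ and all the $\Phi T$ are exact.
\end{lemma}
\begin{proof}
Give $\K'$ the lifted structure. In case (a), let $\B$ be the abelian exact structure on $\rep Q$. In case (b), let $\B$ consist of the exact sequences which split on restriction to the arrow $\iota$. This is hereditary by \ref{lift}. In both cases $T$ sends conflations into $\B$; in (b) this is because $\ker\iota$ is exact. Moreover
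\begin{equation}\label{onto}
\Ext(M,N)\to\Ext_\B(TM,TN)\quad\text{is onto.}
\end{equation}
Indeed, a class on the right is given by off-diagonal blocks for the added linear maps, and the same blocks define an object of $\K'$ over $M\oplus N$.

There is a refinement $\B'$ of $\B$ for which all the $\Phi$ are exact. In case (a), take the split structure. In case (b), each $\Phi$ has a finite resolution by representable functors, so it suffices to make finitely many functors $(C,-)$ exact, with $C$ indecomposable. If $C$ is regular or preinjective then $(C,-)$ is bounded and left exact. If $C$ is preprojective then $\Ext_Q(C,-)$ is bounded and right exact, and its exactness implies that of $(C,-)$. So we may apply \ref{bounded} repeatedly.

The conflations of $\K'$ which $T$ sends into $\B'$ form an exact structure \cite[Section 1]{DRSS99}. Write $\Ext'$ for its extension groups. Composites of coherent functors with $T$ are coherent, being built from the $F_i$ by sums, kernels and cokernels. So \ref{criterion} provides a projective generator and an injective cogenerator.

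Let $N'\to N\to N''$ be a conflation of the new structure and let $\xi''\in\Ext'(M,N'')$. Lift $\xi''$ to $\xi\in\Ext(M,N)$, and lift $T\xi''$ to $\eta\in\Ext_{\B'}(TM,TN)$. Then $\eta-T\xi$ comes from $\Ext_\B(TM,TN')$. By \eqref{onto}, we can alter $\xi$ by an element coming from $\Ext(M,N')$ so that $T\xi=\eta$. Now $\xi\in\Ext'(M,N)$ and $\xi$ lifts $\xi''$. So the new structure is hereditary.
\end{proof}

\section{The reduction}\label{reduction}

Fix $Y\in\T$, and write $Y$ also for its image in any stage. In this section we assume the following self-dual condition:
\begin{equation}\tag{$*$}\label{star}
\text{there is no universal system $(W;W_1,\dots,W_5)$ on $\T$ with $W(Y)=0$.}
\end{equation}

The \textbf{pieces} of a stage are the indecomposable summands of $Y$ in that stage. A functor is \textbf{null} if it vanishes on $Y$. Given a hereditary structure, a functor is \textbf{good} if it has a finite filtration whose factors are coherent, exact, and each either null or simple. The structure is \textbf{adapted} if $S_Z$ is exact for every piece $Z$. Exactness of $S_Z$ forces every deflation onto $Z$ and every inflation from $Z$ to split. So in an adapted structure the pieces are projective and injective.

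Let $\K$ have an adapted structure and let $\K'$ be obtained from $\K$ by finitely many steps. A hereditary structure on $\K'$ is \textbf{compatible} if $\K'\to\K$ is exact and $S_Z$ is good on $\K'$ for every piece $Z$ of $\K$. Good functors on $\K$ are then good on $\K'$, so compatibility is transitive. A compatible structure is adapted. Indeed, if $Z'$ is a piece of $\K'$ then $S_Z(Z')\neq0$ for some piece $Z$ of $\K$, and so $S_{Z'}$ is a factor in any good filtration of $S_Z$.

The aim of this section is to prove the following.

\begin{proposition}\label{step}
Let $\K$ be a stage with an adapted structure, and let $\eps$ be a step with good ends. Then $\K[\eps]$ has a compatible structure.
\end{proposition}

We record a consequence of \eqref{homseq}. If $U(Z)=0$ or $U'(Z)=0$ then $Z$ carries a unique section. In the first case every morphism of $\K$ starting at $Z$ belongs to $\K[\eps]$. In the second case every morphism ending at $Z$ does. This has two consequences.
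\begin{enumerate}[(N1)]
\item A step with a null end changes neither the pieces nor the morphisms between them.
\item If both ends vanish on an indecomposable $Z$ then $S_Z$ remains simple. In particular, if both ends are null and exact then the lifted structure is compatible.
\end{enumerate}

\subsection{Steps with a null end}
The next lemma is the only place where \eqref{star} is used directly.

\begin{lemma}\label{four}
Let $Z$ be a piece of $\K$ and let $C$ be a null coherent functor. If the split sequence with ends $S_Z$ and $C$, in either order, is a step, then $\dim C(N)\leq4$ for all indecomposable $N$.
\end{lemma}
\begin{proof}
By duality we may assume that the step adds a linear map $\beta\colon S_Z(M)\to C(M)$. Suppose that $\dim C(N)\geq5$. Then $N$ is not a piece, so $W=S_N$ is null. Since $\End(N)$ is local with residue field $k$, there are independent $c_1,\dots,c_5\in C(N)$ such that each span $\langle c_1,\dots,c_i\rangle$ is an $\End(N)$-submodule. Let $C_i\subseteq C$ be the subfunctor generated by this span, and put $C_0=0$. Then $C_i/C_{i-1}$ is a non-zero quotient of $(N,-)$. So there is a map $\pi_i\colon C_i\to W$ which kills $C_{i-1}$ and sends $c_i$ to $1\in W(N)=k$. On the new stage, define coherent functors
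\[W_i=\pi_i(C_i\cap\im\beta)\subseteq W.\]

Given subspaces $V_1,\dots,V_5$ of a finite-dimensional space $V$, put
\[M=\bigl(Z\otimes(V_1\oplus\dots\oplus V_5)\bigr)\oplus(N\otimes V),\qquad \beta(v_1,\dots,v_5)=\sum_i c_i\otimes v_i.\]
Then $W(M)=V$ and $C_i(M)\cap\im\beta=\bigoplus_{j\leq i}c_j\otimes V_j$. So $W_i(M)=V_i$. The functor from $\T$ to the new stage is dense, so this contradicts \eqref{star}.
\end{proof}

\begin{lemma}\label{onesided}
Let $\K$ have an adapted structure. Let $Z_1,Z_2$ be pieces, possibly equal, and put $S_i=S_{Z_i}$. Let $\K'$ be obtained from $\K$ by two steps
\[\eps_1\colon 0\to N_2\to E_1\to S_1\to0,\qquad \eps_2\colon 0\to S_2\to E_2\to N_1\to0,\]
both defined on $\K$, where $N_1,N_2$ are null and exact. Define functors on $\K'$ by
\[A=\im\bigl(\K'(Z_1,-)\to S_1\bigr),\qquad B=\im\bigl(S_2\to D\K'(-,Z_2)\bigr).\]
Then $\K'$ has a compatible structure for which $A$ and $B$ are good, and $S_1/A$ and $\ker(S_2\to B)$ are null and exact.
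\end{lemma}
\begin{proof}
The generator $u$ of $S_1(Z_1)$ has a unique lift $\hat u\in E_1(Z_1)$. The map $g\mapsto g\hat u$ restricts to a natural map $\rad(Z_1,-)\to N_2$ on $\K$. Let $C_2$ be its cokernel. Since $Z_1$ is projective and $S_1$ is exact, $\rad(Z_1,-)$ is exact. So $C_2$ is right exact, and it is null.

The push-out of $\eps_1$ along $N_2\to C_2$ is split by the subfunctor generated by $\hat u$. So a section $s$ of $\eps_1$ at $M$ determines a linear map
\[\beta\colon S_1(M)\to C_2(M),\qquad \beta(gu)=\text{the class of }s(gu)-g\hat u.\]
A morphism $g\colon Z_1\to M$ of $\K$ lies in $\K'$ exactly when $s(gu)=g\hat u$, since $\eps_2$ imposes no condition on it. We may alter $g$ by a radical map without changing $gu$. It follows that $A=\ker\beta$. Dually, there is a null left exact subfunctor $C_1\subseteq N_1$ such that a section of $\eps_2$ determines a linear map $\gamma\colon C_1(M)\to S_2(M)$, and $B=\coker\gamma$.

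Subdivide the two steps so that $\beta$ and $\gamma$ are chosen first, and let $\K''$ be the category of triples $(M,\beta,\gamma)$. Either of the two maps can be chosen before the other, so $C_1$ and $C_2$ are bounded by \ref{four}. By \ref{bounded}, we may refine the structure on $\K$ so that both are exact.

The maps $\beta,\gamma$ form a representation of a quiver of type $A_3$ if $Z_1=Z_2$, and of type $A_2\sqcup A_2$ otherwise. By \ref{quiver}(a), $\K''$ has a hereditary structure for which $\K''\to\K$, $A$ and $B$ are exact. If $Z_1=Z_2$, we also require the image of the composite $A\to S_1\to B$ to be exact. The remaining two steps have ends $S_1,\ \ker(N_2\to C_2)$ and $N_1/C_1,\ S_2$. These are exact, so \ref{lift} lifts the structure to $\K'$.

By (N1), $\K'$ has the same pieces as $\K$. Its simple functor at a piece $Z$ is the image of
\[\K'(Z,-)\to S_Z\to D\K'(-,Z).\]
This is $S_Z$ if $Z\neq Z_1,Z_2$. If $Z_1\neq Z_2$, it is $A$ for $Z_1$ and $B$ for $Z_2$. If $Z=Z_1=Z_2$, it is the image of $A\to B$. In each case it is an exact subquotient of $S_Z$, and the layers of $S_Z$ above and below it are exact. Those layers are null because $\beta$ and $\gamma$ vanish on $Y$. All the assertions follow.
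\end{proof}

\begin{lemma}\label{nullend}
Proposition \ref{step} holds if one end of $\eps$ is null.
\end{lemma}
\begin{proof}
By duality, assume that $U'$ is null. We use induction on $\dim U(Y)$. The case where $U$ is null is (N2). If a good filtration of $U$ has at least two non-null factors, subdivide $\eps$ between two of them. The induction hypothesis applies to the first of the resulting steps. It then applies to the second, because good functors remain good.

Otherwise there are $N\subseteq U_1\subseteq U$ with $N$ and $U/U_1$ null and exact, and with $U_1/N$ simple and exact. Subdivide into three steps accordingly. The first is covered by (N2), and $U_1/N$ remains simple after it. The second is covered by \ref{onesided} with $N_1=0$, and the third by (N2).
\end{proof}

\subsection{The general step}

\begin{proof}[Proof of \ref{step}]
We use induction on $\dim U(Y)+\dim U'(Y)$. By \ref{nullend}, and by subdividing as in its proof, we may assume that $U$ and $U'$ have good filtrations with exactly one non-null factor each. The part of $U$ above this factor and the part of $U'$ below it can be postponed to later steps with a null end, to which \ref{nullend} applies. So we may assume that there are exact sequences
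\[0\to N_1\to U\to S_1\to0,\qquad 0\to S_2\to U'\to N_2\to0,\]
where $N_1,N_2$ are null and exact, and $S_i=S_{Z_i}$ for pieces $Z_1,Z_2$.

We choose the section $s$ in three parts. First choose it over $N_1$ and modulo $S_2$. This is a step with ends $N_1,N_2$. It gives a stage $\K_1$, on which $S_1$ and $S_2$ are still simple by (N2). Next choose $s$ modulo $S_2$, and also choose it over $N_1$. These are two steps defined on $\K_1$, of the form in \ref{onesided}. We obtain a stage $\K_2$ with a compatible structure, and functors $A,B$ on $\K_2$. An object of $\K_2$ is an object $M$ of $\K$ with a section specified up to adding a linear map $S_1(M)\to S_2(M)$. The remaining step $\eps_3$ has ends $S_1,S_2$. By (N1), $\K_2$ has the same pieces as $\K$, with the same morphisms between them.

\textbf{Case 1}: \emph{$E(\theta)\neq0$ for some radical map $\theta\colon Z_1\to Z_2$.}

On pieces we have $U=S_1$ and $U'=S_2$, and both functors kill $\theta$. So $E(\theta)$ is induced by an isomorphism $S_1(Z_1)\to S_2(Z_2)$. Let $f\colon M\to Z_1$ and $g\colon Z_2\to M$ be morphisms in $\K$. Then $U(g\theta f)=0$, and $E(g\theta f)$ is the composite
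\[E(M)\to S_1(M)\xrightarrow{f}S_1(Z_1)\cong S_2(Z_2)\xrightarrow{g}S_2(M)\to E(M).\]
Here $f$ can induce any functional on $S_1(M)$, and $g$ any vector of $S_2(M)$. So every linear map $t\colon S_1(M)\to S_2(M)$ is induced by a sum $\rho$ of such radical endomorphisms. The automorphism $1+\rho$ of $M$ is an isomorphism $(M,s)\to(M,s+t)$.

Thus $\K[\eps]\to\K_2$ is bijective on isomorphism classes. It preserves direct sums, so it is also bijective on isomorphism classes of indecomposables. Hence simple functors on $\K_2$ remain simple, and the lifted structure is compatible.

\textbf{Case 2}: \emph{$E(\theta)=0$ for all radical maps $\theta\colon Z_1\to Z_2$.}

Subdivide $\eps_3$ so that its first part is
\[\eps_4\colon\quad 0\to B\to E_4\to A\to0.\]
The other parts have good ends, one of which is null. By \ref{nullend}, it suffices to find a compatible structure on $\K_3=\K_2[\eps_4]$.

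The sequence $\eps_4$ splits. To see this, lift the generator of $A(Z_1)$ to $\hat u\in E_4(Z_1)$. Choose a functional $\ell$ on $E_4(Z_2)$ which is non-zero on $B(Z_2)$ and, if $Z_1=Z_2$, vanishes on $\hat u$. Since $E_4$ kills radical maps $Z_1\to Z_2$, we have $\ell(g\hat u)=0$ for all $g\colon Z_1\to Z_2$. By the definition of $A$, the subfunctor generated by $\hat u$ maps onto $A$. By the definition of $B$, any non-zero element of $B(M)$ has non-zero image in $B(Z_2)$ under some $M\to Z_2$. So this subfunctor meets $B$ in zero, and it splits $\eps_4$.

An object of $\K_3$ is therefore an object $M$ of $\K_2$ with a linear map $x\colon A(M)\to B(M)$. Let $\iota\colon A\to B$ be the composite through $S_1=S_2$ if $Z_1=Z_2$, and let $\iota=0$ otherwise. The cokernel of $\iota$ is exact. As in \ref{quiver}(b), we have a functor $T$ from $\K_3$ to Kronecker modules.

\emph{Claim. If $J$ is an indecomposable summand of $TY$ then $S_JT$ is a simple functor on $\K_3$.}

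Write $J=(V_1,V_2;\iota,x)$. Suppose first that $Z_1\neq Z_2$. Then $\iota=0$ on $J$, so $J=TZ_J$, where $Z_J$ lies over $(Z_1\otimes V_1)\oplus(Z_2\otimes V_2)$. Suppose instead that $Z_1=Z_2$. Then $\iota$ is invertible on $J$, so $J\cong TZ_J$, where $Z_J$ lies over $Z_1\otimes V_1$. In both cases the maps
\begin{equation}\label{full}
\K_3(Z_J,M)\to(J,TM),\qquad \K_3(M,Z_J)\to(TM,J)
\end{equation}
are onto. In the first case, this holds because $A$ and $B$ are the simple functors of $\K_2$ at $Z_1$ and $Z_2$, so any pair of linear maps is induced by a morphism of $\K_2$. In the second case, a map $J\to TM$ is determined by its component $V_1\to A(M)$. This component is induced by a morphism $Z_J\to M$ of $\K_2$, by the definition of $A$. Dually, a map $TM\to J$ is determined by its component $B(M)\to V_2$, which is induced by a morphism of $\K_2$. These morphisms commute with $x$, so they lie in $\K_3$.

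The kernel of $\End(Z_J)\to\End(J)$ consists of radical maps of $\K_2$, so it is nilpotent. Hence $Z_J$ is indecomposable. If $J$ is a summand of $TM$ then \eqref{full} gives maps $Z_J\to M\to Z_J$ with invertible composite. So $S_JT$ is one-dimensional on $Z_J$ and zero on all other indecomposables. This proves the claim.

The simple functors of $\K_2$ at $Z_1$ and $Z_2$ are among $A$, $B$ and $\im\iota$. So on $\K_3$ each has the form $\Phi T$ with $\Phi$ coherent. Such a $\Phi$ has a finite filtration by coherent subfunctors in which each factor either vanishes on $TY$ or is $S_J$ for a summand $J$ of $TY$. Indeed, a non-zero element of $\Phi(J)$ generates a coherent subfunctor with quotient $S_J$, and we use induction on $\dim\Phi(TY)$.

By \ref{quiver}(b), $\K_3$ has a hereditary structure for which $\K_3\to\K_2$ and the composites of all these factors with $T$ are exact. By the claim, the functors $\Phi T$ are then good. The simple functors at the other pieces of $\K_2$ remain simple by (N2). So this structure is compatible.
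\end{proof}

\section{A characterisation of tame algebras}\label{generators}

\begin{theorem}\label{char}
The following are equivalent.
\begin{enumerate}
\item $R$ is tame.
\item There is no universal system on $\md R$.
\item Every $L\in\md R$ is a direct summand of a generator-cogenerator $X\in\md R$ with $\gldim\End_R(X)\leq3$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of $(1)\Rightarrow(2)$]
Let $\Lambda$ be the path algebra of the five-subspace quiver, which is wild. A universal system defines an interpretation functor $\Md R\to\Md\Lambda$. Add to it the functor $M\mapsto M\otimes_kS$, where $S$ is the sum of the five simple injective $\Lambda$-modules. Every finite-dimensional $\Lambda$-module is the sum of a system of subspaces and a module in $\add S$. So it is a summand of a module in the image. By \ref{GP}, $R$ is not tame.
\end{proof}

\begin{proof}[Proof of $(2)\Rightarrow(3)$]
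Let $\T$ be the category of maps $f\colon P_1\to P_0$ between finitely generated projective $R$-modules. It is functorially finite in the category of all maps in $\md R$: approximate one term by a projective, take the pull-back or push-out, and approximate the other term. The latter category is the module category of a triangular matrix algebra, so $\T$ is dualising. The functor $\coker\colon\T\to\md R$ is full and dense. Let $Y$ be the direct sum of
\[Y_0=(R\xrightarrow{1}R)\oplus(R\to0)\]
and a projective presentation of $R\oplus DR\oplus L$.

Condition \eqref{star} holds. For suppose that $(W;W_i)$ is a universal system on $\T$ with $W(Y_0)=0$. Compose it with the functorial projective presentation
\[M\mapsto(M\otimes_kR\otimes_kR\to M\otimes_kR).\]
This gives coherent functors on $\md R$. Two presentations of the same module differ only by summands in $\add Y_0$. So the composite system is universal, contrary to (2).

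Choose ideals $R=J_0\supset J_1\supset\dots\supset J_l=0$ whose successive factors are simple bimodules. Let $\T_r$ be the category of triples $(P_1,P_0,\bar f)$ with $\bar f\colon P_1\to P_0/P_0J_r$. Its morphisms are the pairs of maps of projectives which commute with $\bar f$. Then $\T_l=\T$, and $\T_0$ is the category of pairs of projectives. The category $\T_0$ is a stage with finitely many indecomposables. Its split exact structure is adapted, and all functors on it are good.

Write $J_r/J_{r+1}\cong S'\otimes_kS$, with $S'$ a simple left module and $S$ a simple right module. Define functors on $\T_0$ by
\[U=D\Hom_R(P_1,S),\qquad U'=P_0\otimes_RS'.\]
Pulling back $P_0/P_0J_{r+1}\to P_0/P_0J_r$ along $\bar f$ gives an exact sequence of modules $0\to U'\otimes_kS\to C\to P_1\to0$, functorial on $\T_r$. It splits for each object, and its splittings correspond to the lifts of $\bar f$ modulo $J_{r+1}$. Applying $D\Hom_R(-,S)$ gives a sequence of functors
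\[\eps_r\colon\quad0\to U'\to D\Hom_R(C,S)\to U\to0.\]
Retractions $C\to U'\otimes_kS$ correspond naturally to linear retractions $D\Hom_R(C,S)\to U'$. So $\T_{r+1}\cong\T_r[\eps_r]$, and $\eps_r$ is a step whose ends come from $\T_0$.

Applying \ref{step} $l$ times, we get an adapted structure on $\T$ whose conflations are split in each degree. In particular $Y$ is projective. Let $P$ be a projective generator and put $X=\coker P$. After enlarging $P$, the module $X$ has $R\oplus DR\oplus L$ as a summand.

The functor $f\mapsto\ker f$ is represented by $R\to0$, so it is exact. By the snake lemma $\coker$ is exact. Since $\coker$ is full and $P$ is projective, $\coker$ takes conflations to $X$-exact sequences. Every object of $\T$ has a resolution of length at most one by objects of $\add P$. Taking cokernels and using \ref{auslander}, we obtain $\gldim\End(X)\leq3$.
\end{proof}

The last implication uses a non-vanishing Yoneda product at a general point of a family of modules, as in Oppermann's lower bounds for representation dimension \cite{Opp09}.

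\begin{proof}[Proof of $(3)\Rightarrow(1)$]
Let $\Lambda$ be given by the quiver with vertices $1,2,3$, arrows $a_0,a_1,a_2\colon1\to2$ and $b_0,b_1,b_2\colon2\to3$, and relations $a_ib_j=a_jb_i$. The $\Lambda$-modules on which $a_0$ and $b_0$ are invertible form an extension-closed subcategory, which we identify with the category of $k[x,y]$-modules.

Suppose that $R$ is wild. Choose an exact functor $F\colon\md\Lambda\to\md R$ which preserves indecomposability and reflects isomorphism type. It is faithful and has the right adjoint $G=\Hom_R(F\Lambda,-)$. Each unit map $\eta\colon N\to GFN$ is a split monomorphism (an observation of Nagase, see \cite[Section 1]{GP16}). Indeed, $F\eta$ is a split monomorphism. So $\eta$ is injective and $GFN\cong N\oplus\coker\eta$, and then $\eta$ splits by Miyata's theorem \cite{Miy67}.

Choose $X$ as in (3) with $F\Lambda$ as a summand. The functor $\Hom_R(X,F-)$ on $\md\Lambda$ is left exact, hence representable. So on finite-dimensional $k[x,y]$-modules it has the form $\Hom_{k[x,y]}(C,-)$ with $C$ finitely generated. Choose a point $p=(p_1,p_2)$ at which $C$ is locally free, and let $N$ be the simple $k[x,y]$-module at $p$. Then $F$ takes every self-extension of $N$ to an $X$-exact sequence.

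Let $\xi$ be the self-extension of $N$ on which $x-p_1\neq0$ and $y-p_2=0$. Define $\xi'$ with the roles of the variables exchanged. By \ref{auslander}, the product of $F\xi$ and $F\xi'$ is zero in the exact structure of $X$-exact sequences. The functor $G$ is exact on this structure. So by naturality of $\eta$,
\[\eta_*(\xi\cdot\xi')=\eta^*(GF\xi\cdot GF\xi')=0\quad\text{in }\Ext^2_\Lambda(N,GFN).\]
As $\eta$ splits, $\xi\cdot\xi'=0$. Hence there is a $\Lambda$-module with a filtration having three factors $N$ and inducing the extensions $\xi$ and $\xi'$. It is a three-dimensional $k[x,y]$-module. On it, $x-p_1$ and $y-p_2$ act by strictly upper triangular matrices with superdiagonals $(1,0)$ and $(0,1)$, in some order. Such matrices do not commute, a contradiction. So $R$ is not wild, and it is tame by Drozd's theorem.
\end{proof}

\section{Algorithms for hereditary algebras}\label{algorithms}

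From now on $k$ is recursive. Finite-dimensional algebras and modules are given by matrices. Hom-spaces, Ext-spaces, kernels and cokernels can then be computed by linear algebra, and eigenvalues can be found by search.

\begin{lemma}\label{homext}
There is an algorithm which, given a finite-dimensional hereditary algebra $H$ and $B,C,Z\in\md H$, decides whether some $V\in\Md H$ satisfies
\[\Hom(B,V)=0,\qquad\Ext(C,V)=0,\qquad\Hom(Z,V)\neq0.\]
\end{lemma}
\begin{proof}
We keep a finite list of non-zero modules, each marked with the condition $\Hom(-,V)=0$, the condition $\Ext(-,V)=0$, or both. We start with $B$ and $C$. Zero modules are always discarded.

Suppose that $g\colon B'\to C'$ is a non-zero map between distinct entries, where $B'$ carries the Hom condition and $C'$ carries the Ext condition. These conditions imply $\Hom(\im g,V)=0$ and, since $H$ is hereditary, $\Ext(\im g,V)=0$. When both of these hold, $\ker g$ has the same Hom and Ext groups with $V$ as $B'$, and $\coker g$ has the same groups as $C'$. So we obtain an equivalent list on replacing $B'$ by $\ker g$ and $C'$ by $\coker g$, with the same marks, and adding $\im g$ with both marks.

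Suppose that an entry with both marks has a non-scalar endomorphism. Subtracting an eigenvalue gives a non-zero non-invertible endomorphism $g$. In the same way, we may replace the entry by $\ker g$ and $\im g$, each with both marks.

Each operation lowers the sum of the squares of the dimensions of the entries. So we reach a list to which neither applies. Let $\mathcal H$ and $\mathcal E$ be the sets of its entries carrying the Hom condition and the Ext condition. The only non-zero maps from an entry of $\mathcal H$ to an entry of $\mathcal E$ are scalar endomorphisms of entries in $\mathcal H\cap\mathcal E$.

Starting with $Z$, repeatedly factor out the image of a non-zero map from a member of $\mathcal H$. We arrive at a quotient $V_0$ of $Z$ with $\Hom(\mathcal H,V_0)=0$. We claim that $V$ exists if and only if $V_0\neq0$. If $V_0=0$ then $Z$ is filtered by quotients of members of $\mathcal H$, so $\Hom(\mathcal H,V)=0$ forces $\Hom(Z,V)=0$.

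Suppose that $V_0\neq0$. If $\Hom(\mathcal H,V_n)=0$ and $0\to V_n\to V_{n+1}\to C'\to0$ is non-split with $C'\in\mathcal E$, then $\Hom(\mathcal H,V_{n+1})=0$. Indeed, for $B'\in\mathcal H$ either $\Hom(B',C')=0$, or $B'=C'$ and the connecting map $k=\End(C')\to\Ext(C',V_n)$ is injective. Each such extension kills its own class in $\Ext(C',-)$. We can therefore build a finite or countable chain $V_0\subseteq V_1\subseteq\cdots$ in which every class in every $\Ext(C',V_n)$, with $C'\in\mathcal E$, eventually becomes zero. The functors $\Hom(B',-)$ and $\Ext(C',-)$ commute with direct limits. So the union $V$ satisfies all the conditions on the list, and $Z\to V_0\subseteq V$ is non-zero.
\end{proof}

A \textbf{pencil} is a tuple $L=(L_1,\dots,L_r)$ of matrices of the same size. For a representation $V=(v_t\colon V_1\to V_0)_{1\leq t\leq r}$ of the $r$-Kronecker quiver, of any dimension, put $L(V)=\sum_tL_t\otimes v_t$.

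\begin{proposition}\label{pencils}
There is an algorithm which, given pencils $L,L',L''$, decides whether there is a representation $V$ with $L(V)$ injective, $L'(V)$ surjective and $L''(V)$ not surjective.
\end{proposition}
\begin{proof}
The dual of $L(V)$ is the transposed pencil evaluated at $DV$. Taking duals in both directions, it is equivalent to decide whether three given pencils can be made surjective, injective and not injective, respectively.

Let $H$ be the path algebra. For any pencil $L$ we can write down a map $\sigma$ between finitely generated projective $H$-modules with $L(V)=\Hom(\sigma,V)$. As $H$ is hereditary, $\sigma$ is the direct sum of $\ker\sigma\to0$ and a projective resolution of $\coker\sigma$. So $L(V)$ is injective if and only if $\Hom(\coker\sigma,V)=0$. It is surjective if and only if $\Hom(\ker\sigma,V)=0=\Ext(\coker\sigma,V)$. Now apply \ref{homext}.
\end{proof}

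\section{Decidability for theories of modules over finite-dimensional algebras}\label{main}

\begin{theorem}\label{mainthm}
Let $k$ be a recursive algebraically closed field.
\begin{enumerate}
\item There is an algorithm which, given a tame finite-dimensional $k$-algebra $R$ and a sentence, decides whether the sentence holds in all $R$-modules.
\item Let $R$ be a wild finite-dimensional $k$-algebra. Then no recursive set of sentences contains all those true in every $R$-module and none of those false in some finite-dimensional $R$-module.
\end{enumerate}
In particular, the theory of $R$-modules is decidable if and only if $R$ is tame.
\end{theorem}

\begin{proof}[Proof of (1)]
By Section \ref{baurmonk}, it suffices to answer \eqref{Q}. Given a pp-pair $\phi/\psi$, compute free realisations $(C,\bar c)$ of $\phi$ and $(C',\bar c')$ of $\psi$. There is a map $C\to C'$ taking $\bar c$ to $\bar c'$, and an exact sequence
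\[(C'\oplus C/\langle\bar c\rangle,-)\to(C,-)\to\phi/\psi\to0.\]
Let $L$ be the direct sum of the modules $C$, $C'$ and $C/\langle\bar c\rangle$ for the two given pairs $F$ and $G$.

Search for a module $X=R\oplus DR\oplus L\oplus L'$ with $\gldim\End(X)\leq3$. The search ends by \ref{char}. The condition can be tested, as follows. The radical of $\Gamma=\End(X)$ is found by searching for a nilpotent ideal together with an isomorphism from the quotient to a product of matrix algebras. Whether a third syzygy of $\Gamma/\rad\Gamma$ is projective is then a question of linear algebra.

By the choice of $L$, the functors $F$ and $G$ are right exact on $X$-exact sequences. Let $\gamma_1,\dots,\gamma_r$ be a basis of $\Gamma$. The homomorphisms $d\colon X\otimes V_1\to X\otimes V_0$ are exactly the maps $\sum_t\gamma_t\otimes v_t$, where $V=(v_t)$ is a representation of the $r$-Kronecker quiver. For a coherent functor $\Phi$ we have $\Phi(d)=\sum_t\Phi(\gamma_t)\otimes v_t$, which is the value of a pencil at $V$. Consider the following conditions on $V$:
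\begin{enumerate}[(a)]
\item $d$ and $\Ext_R(X,d)$ are injective;
\item $G(d)$ is surjective;
\item $F(d)$ is not surjective.
\end{enumerate}
Condition (a) says that $0\to X\otimes V_1\to X\otimes V_0\to\coker d\to0$ is $X$-exact. Given (a), conditions (b) and (c) say that $G(\coker d)=0$ and $F(\coker d)\neq0$. By \ref{auslander}, every $R$-module is isomorphic to $\coker d$ for some $d$ satisfying (a). So the answer to \eqref{Q} is yes if and only if some $V$ satisfies (a), (b) and (c). The pencils involved are computable, so \ref{pencils} decides this.
\end{proof}

\begin{proof}[Proof of (2)]
By \ref{char}, there is a universal system $(W;W_1,\dots,W_5)$ on $\md R$. Fix pp-formulas defining it. Statements about the system $(W(M);W_i(M))$ then translate effectively into sentences about $M$.

There is a sentence saying that $W=W_1\oplus W_2$, that $W_3$ is the graph of an isomorphism $W_1\to W_2$, and that $W_4,W_5$ are graphs of linear maps $W_1\to W_2$. When it holds, these graphs define two endomorphisms $x,y$ of $W_1$. Every finite-dimensional space with two endomorphisms arises in this way from a finite-dimensional $R$-module.

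Let $q$ be a quasi-identity in the variables $z_1,\dots,z_m$. Choose distinct $\lambda_0,\dots,\lambda_m\in k$ and polynomials $e_i\in k[x]$ with $e_i(\lambda_j)=\delta_{ij}$. Put
\[w_i=e_0\,y\,e_i\,y\,e_0\in k\langle x,y\rangle\qquad(1\leq i\leq m).\]
Let $\sigma_q$ say that, if the subspaces define $x,y$ as above and the endomorphisms $w_1,\dots,w_m$ satisfy the hypothesis of $q$, then they satisfy its conclusion. The sentence $\sigma_q$ is computable from $q$. If $q$ holds in every semigroup then $\sigma_q$ holds in every $R$-module.

Suppose that $q$ fails for elements $z_1,\dots,z_m$ of a finite semigroup. Represent the semigroup faithfully on a finite-dimensional space $V$. Take the direct sum of copies $V_0,\dots,V_m$ of $V$, and let $x$ act on $V_i$ as $\lambda_i$. Let $y$ have the components $1\colon V_0\to V_i$ and $z_i\colon V_i\to V_0$ for $1\leq i\leq m$, and no others. Then $w_i$ acts as $z_i$ on $V_0$ and as zero on the other copies. So $\sigma_q$ fails in some finite-dimensional $R$-module. The result now follows from \ref{gurevich}.
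\end{proof}

\begin{cor}\label{infinitefields}
Let $R$ be a finite-dimensional algebra over an infinite recursive field $K$. If $R\otimes_K\overline K$ is tame then the theory of $R$-modules is decidable.
\end{cor}
\begin{proof}
By \cite{Rab60}, $\overline K$ can be given as a recursive field with a recursive embedding of $K$. A pp-pair over $R$ takes the same value on an $R\otimes_K\overline K$-module as on its restriction to $R$. For an $R$-module $M$, the restriction of $M\otimes_K\overline K$ is a direct sum of copies of $M$. So \eqref{Q} has the same answer over $R$ as over $R\otimes_K\overline K$, and \ref{mainthm}(1) applies.
\end{proof}

\end{document}
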